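# The Kadison–Kastler conjecture fails for every separable exact non-nuclear C\*-algebra

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that a separable exact C\*-algebra is isomorphic to every C\*-algebra sufficiently close to it if and only if it is nuclear. In any faithful representation, every Kadison–Kastler neighbourhood of a separable exact non-nuclear C\*-algebra contains continuum many pairwise non-isomorphic separable non-exact C\*-algebras. This applies to $C^*_r(\mathbb F_2)$. It disproves the isomorphism form of the Kadison–Kastler conjecture for separable C\*-algebras, and shows that exactness does not pass to close algebras.

## Introduction

For C\*-algebras $A,B$ on one Hilbert space, let $d(A,B)$ be the Hausdorff distance between their unit balls, and let $d_{cb}(A,B)=\sup_r d(M_r(A),M_r(B))$. Kadison and Kastler [KK] conjectured that sufficiently close algebras are isomorphic. Call $A\subset B(\mathcal H)$ *Kadison–Kastler stable* if every C\*-algebra on $\mathcal H$ sufficiently close to $A$ is $*$-isomorphic to $A$.

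### Previous results

Choi and Christensen [CC] found non-separable counterexamples, so the conjecture has since been posed for separable C\*-algebras. Christensen, Sinclair, Smith, White and Winter [CSSWW] proved that separable nuclear C\*-algebras are Kadison–Kastler stable.

Without nuclearity, algebras with small $d_{cb}$ have the same ideal lattice [Ph], K-theory and traces [Kh, CSSW]. Perera, Toms, White and Winter [PTWW] proved that they have the same Cuntz semigroup. Whether exactness passes to close algebras was asked in [CSSW] and left open in [PTWW].

Preprints of OpenAI from 2026 solve Kadison's similarity problem [O1] and prove the conjecture for von Neumann algebras [O2]. A third [O3] constructs close separable C\*-algebras that are not unitarily conjugate in the given representation. It expressly makes no claim of abstract non-isomorphism. None of our proofs depends on these preprints.

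### New results

**Theorem A.** *Let $A\subset B(\mathcal H)$ be a separable, exact, non-nuclear C\*-algebra, and let $\varepsilon>0$. There is a family of $2^{\aleph_0}$ separable C\*-algebras $B\subset B(\mathcal H)$ such that:*

1. *each has $d_{cb}(A,B)<\varepsilon$ and the same weak closure as $A$;*
2. *none is exact;*
3. *none is isomorphic to a C\*-subalgebra of another.*

Combining this with [CSSWW] gives a characterization.

**Corollary.** *A separable exact C\*-algebra, in any faithful representation, is Kadison–Kastler stable if and only if it is nuclear. In particular, for a countable exact group $\Gamma$, the algebra $C^*_r(\Gamma)$ is Kadison–Kastler stable if and only if $\Gamma$ is amenable.*

The conjecture also fails when both algebras are required to be exact.

**Theorem B.** *For every $\varepsilon>0$ there are non-isomorphic separable unital exact C\*-algebras $A_0,A_1$ with $d_{cb}(A_0,A_1)<\varepsilon$.*

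The first step of our proof has a consequence for tensor products. Its second assertion was known for QWEP algebras [Ki]; to my knowledge the general statement is new.

**Theorem C.** *A C\*-algebra $A$ is nuclear if $A\otimes_{\max}C^*_r(\mathbb F_2)=A\otimes_{\min}C^*_r(\mathbb F_2)$. Every exact C\*-algebra with the local lifting property is nuclear.*

Finally, [PTWW] showed that stability passes to close algebras when one of them has stable rank one. We remove that hypothesis.

**Theorem D.** *If $A\cong A\otimes\mathcal K$, $B$ is $\sigma$-unital and $d(A,B)<1/3$, then $B\cong B\otimes\mathcal K$.*

We do not decide which non-exact algebras are Kadison–Kastler stable, nor whether $\mathcal Z$-stability passes to close algebras [STW, §27].

### Method

In §2 we use non-injectivity to make a small deformation of a free semicircular system that is not continuous for a minimal tensor norm. In §3 and §4 we reproduce this deformation approximately inside $A$. In §5 we do so infinitely often. The main point is that the errors do not add up, because each perturbation can be made to almost fix the earlier ones.

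Several ideas come from earlier work. Lemma 2.1 integrates, with general operator coefficients, a derivation of Pisier [Pi2], and is a Fock space analogue of the deformation in [PS]. Tensor norms distinguish close inclusions in [O3]. The row and column argument in Lemma 2.2 is in the spirit of [Pi1]. The use of cones and quasicentral approximate units follows Kirchberg [Ki], and testing against matrix sequences follows [JP, HT].

## 1. Conventions and quoted results

The symbol $\otimes$ denotes the minimal tensor product. Linear maps act entrywise on matrices and tuples, and an operator $T$ is identified with its amplifications $1_r\otimes T$. For a C\*-algebra $D$, put $CD=C_0((0,1],D)$ and $D_\infty=\ell^\infty(D)/c_0(D)$. Let $D_\omega$ be the norm ultrapower along a fixed free ultrafilter $\omega$. For a finite tuple $a=(a_j)$, put
$$\|a\|_{rc}=\max\Big(\big\|\sum a_j^*a_j\big\|,\big\|\sum a_ja_j^*\big\|\Big)^{1/2}.$$

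Let $\mathcal F$ be the Hilbert space with orthonormal basis $|w\rangle$ indexed by the words in $1,\dots,n$. Put $\Omega=|\emptyset\rangle$ and let $P$ be the projection onto $\mathbb C\Omega$. Define $\ell_j|w\rangle=|jw\rangle$, $s_j=\ell_j+\ell_j^*$ and $\mathcal S=C^*(1,s_1,\dots,s_n)$. The vector $\Omega$ is cyclic for $\mathcal S$ and defines a trace $\tau$. We have
$$\|a\|_{rc}\le\Big\|\sum a_j\otimes s_j\Big\|\le2\|a\|_{rc}.\tag{1}$$

Besides standard material (see [BO]), we use the following facts.

**(F1)** [Ha] For finite tuples of operators, $\|\sum c_j\otimes x_j\|\le\|c\|_{rc}\|\sum x_j\otimes\bar x_j\|^{1/2}$.

**(F2)** [Ch] For a unital C\*-algebra $D\subset B(H)$ and $T\in B(H)$, we have $\operatorname{dist}(T,D')=\frac12\|\operatorname{ad}(T)|_D\|_{cb}$.

**(F3)** [Ha] A non-injective finite von Neumann algebra has a nonzero direct summand containing unitaries $v_1,\dots,v_q$ with $\|\sum v_i\otimes\bar v_i\|<q$.

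**(F4)** [Wi] Let $A\subset D$ be a unital inclusion and $\pi:A\to B(H)$ a unital representation. A completely bounded $A$-bimodule map from an $A$-sub-bimodule of $D$ to $B(H)$ extends to an $A$-bimodule map on $D$ with the same cb norm.

**(F5)** [AAP] If $\varphi$ is a pure state of a separable C\*-algebra $A$, there is a positive $e\in A_\omega$ of norm one with $eae=\varphi(a)e^2$ for all $a\in A$.

**(F6)** [HT] There are self-adjoint matrices $X_1^{(m)},\dots,X_n^{(m)}\in M_m$ such that $\operatorname{tr}p(X^{(m)})\to\tau(p(s))$ and $\|p(X^{(m)})\|\to\|p(s)\|$ for every noncommutative polynomial $p$.

Fix such matrices for each $n$, and write
$$N_m(a)=\Big\|\sum_{j=1}^n a_j\otimes X_j^{(m)}\Big\|.$$
By (F6), $\mathcal S$ embeds in $\prod M_m/\bigoplus M_m$. The definition of exactness and (1) therefore give
$$\limsup_m N_m(a)\le2\|a\|_{rc}\qquad\text{if $D$ is exact and }a\in M_r(D)^n.\tag{2}$$

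## 2. Deforming a semicircular system

**Lemma 2.1.** *Let $x_1,\dots,x_n\in B(H)$ be self-adjoint with $\|\sum x_j\otimes\bar x_j\|\le t^2$, where $0<t<1$. Put $\lambda=t/(1-t)^2$. For $u\in[0,1]$ there are unital $*$-homomorphisms $\sigma_u:\mathcal S\to B(\mathcal F\otimes H)$ with*
$$\sigma_u(s_j)=s_j\otimes1+uP\otimes x_j,\qquad\|\sigma_u-\sigma_v\|_{cb}\le2\lambda|u-v|.$$
*There is also a path $(T_u)$ in $B(\mathcal F\otimes H)$, with Lipschitz constant at most $\lambda e^\lambda$, such that $T_0=1$ and $T_u\sigma_0(y)=\sigma_u(y)T_u$ for $y\in\mathcal S$.*

*Proof.* For a word $\gamma$, let $\tilde\gamma$ be its reversal, let $\ell_\gamma$ and $x_\gamma$ be the corresponding products, and put $R_\gamma|w\rangle=|w\gamma\rangle$. The operators
$$W_w=\sum_{w=\alpha\beta}\ell_\alpha\ell_{\tilde\beta}^*$$
satisfy $W_\emptyset=1$ and $W_w\Omega=|w\rangle$. They also satisfy $s_jW_w=W_{jw}+W_{w'}$, where the last term is present only if $w=jw'$. So they form a basis of the unital algebra generated by the $s_j$, and that algebra is free. Thus $\sigma_u$ is well defined on polynomials.

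We claim that $\sigma_u(W_w)=W_w\otimes1+\Delta_w$, where
$$\Delta_w=\sum_{w=\alpha\gamma\beta,\ \gamma\ne\emptyset}u^{|\gamma|}\,|\alpha\rangle\langle\tilde\beta|\otimes x_\gamma .$$
It suffices to check the recursion. First, $(\ell_j^*\otimes1)\Delta_w$ is $\Delta_{w'}$ if $w=jw'$, and is zero otherwise. Next, the terms of $\Delta_{jw}$ fall into three groups:

- those with $\alpha\neq\emptyset$ sum to $(\ell_j\otimes1)\Delta_w$;
- the term with $\alpha=\emptyset$ and $|\gamma|=1$ is $uPW_w\otimes x_j$;
- those with $\alpha=\emptyset$ and $|\gamma|\ge2$ sum to $(uP\otimes x_j)\Delta_w$.

This proves the claim.

Put $\Phi(y)=y-\sum_jR_jyR_j^*$. Then $\|\Phi\|_{cb}\le2$ and $\Phi(\ell_\alpha\ell_\beta^*)=|\alpha\rangle\langle\beta|$. Hence, for each fixed $\gamma$,
$$R_\gamma^*\Phi(W_w)=\sum_{w=\alpha\gamma\beta}|\alpha\rangle\langle\tilde\beta|=\Phi(W_w)R_{\tilde\gamma}.$$
For any matrix $y$ of polynomials we obtain the finite sum
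$$\sigma_u(y)=y\otimes1+\sum_{k\ge1}u^k\sum_{|\gamma|=k}c_\gamma\otimes x_\gamma,\qquad c_\gamma=R_\gamma^*\Phi(y)=\Phi(y)R_{\tilde\gamma}.$$

The $R_\gamma$ with $|\gamma|=k$ are isometries with orthogonal ranges. The two formulas for $c_\gamma$ therefore give $\|(c_\gamma)_{|\gamma|=k}\|_{rc}\le2\|y\|$. Also $\sum_{|\gamma|=k}x_\gamma\otimes\bar x_\gamma=(\sum x_j\otimes\bar x_j)^k$. By (F1), the coefficient of $u^k$ has norm at most $2t^k\|y\|$. So $\sigma_u$ is bounded and extends to $\mathcal S$. The cb estimate follows from $\sum kt^k=\lambda$.

Apply (F2) to $(\sigma_v\oplus\sigma_u)(\mathcal S)$ and an off-diagonal matrix unit. This gives an intertwiner from $\sigma_v$ to $\sigma_u$ within $\lambda|u-v|$ of $1$. Multiplying such intertwiners gives a path with the required properties on $2^{-k}\mathbb Z\cap[0,1]$. Take a pointwise weak\* cluster point as $k\to\infty$, and extend from the dyadic rationals by continuity. ∎

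**Lemma 2.2.** *Let $\pi_0$ be a unital representation of a unital C\*-algebra $A$ on $H_0$, with $\pi_0(A)''$ not injective. Let $\pi=\pi_0\otimes1$ on $H=H_0\otimes L^2(\mathbb R)$, and let $t>0$. There are self-adjoint $x_1,\dots,x_n\in\pi(A)'$ with $\|\sum x_j\otimes\bar x_j\|\le t^2$ for which the finite number*
$$K=\sup\Big\{\Big\|\sum\pi(d_j)x_j\Big\|:\ r\ge1,\ d\in M_r(A)^n,\ \|d\|_{rc}\le1\Big\}$$
*is at least $20$.*

*Proof.* The algebra $Q=\pi_0(A)'$ is not injective. By Takesaki duality, its continuous core is semifinite and not injective. The core is the fixed point algebra of an action of $\mathbb R$ on $Q\,\bar\otimes\,B(L^2(\mathbb R))=\pi(A)'$. So it is the range of a conditional expectation $\mathbb E$ on $\pi(A)'$.

Some corner of the core of finite trace is not injective. By (F3) there is such a corner $M$, with unit $p$, containing unitaries with $\|\sum_{i=1}^qv_i\otimes\bar v_i\|\le\kappa$, where $0<\kappa<q$. Take the real and imaginary parts of the $q^k$ products of length $k$ of the $v_i$, and multiply them by $t\kappa^{-k/2}$. Call the resulting elements $x_j$. If $v=a+ib$ with $a,b$ self-adjoint, then $a\otimes\bar a+b\otimes\bar b$ is the real part of $v\otimes\bar v$. Hence
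$$\Big\|\sum x_j\otimes\bar x_j\Big\|\le t^2,\qquad\sum x_j^2=t^2(q/\kappa)^kp.$$

By (1), the $A$-bimodule map $\sum d_j\otimes s_j\mapsto\sum\pi(d_j)x_j$ has cb norm at most $K$. Extend it by (F4) to a map $\mu$ on $A\otimes B(\mathcal F)$. Bimodularity gives $\mu(1\otimes B(\mathcal F))\subset\pi(A)'$. Put
$$\alpha_j=p\,\mathbb E(\mu(1\otimes\ell_j))\,p,\qquad\beta_j=p\,\mathbb E(\mu(1\otimes\ell_j^*))\,p.$$
Then $x_j=\alpha_j+\beta_j$, $\sum\alpha_j\alpha_j^*\le K^2p$ and $\sum\beta_j^*\beta_j\le K^2p$. The triangle inequality in $L^2(M)^n$, for the normalized trace, gives $t(q/\kappa)^{k/2}\le2K$. Choose $k$ large. ∎

## 3. Embedding a mapping cylinder in $A_\infty$

In this section $A$ is separable and unital, and $\pi$ is a unital factor representation, not of type I, on a separable Hilbert space $H$.

Suppose that $\rho$ is a unital representation of $A$, and that $D$ is a C\*-algebra on the same space with $\rho(A)D\subset D$. Define
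$$Z(\rho,D)=\{(a,f)\in A\oplus C([0,1],\rho(A)+D):\ f-\rho(a)\in CD\}.$$
Identify $a\in A$ with $(a,\rho(a))$. Then $Z(\rho,D)$ is the vector space direct sum of $A$ and the ideal $CD$. For $w=(a,f)$ write $w(u)=f(u)$.

An *$A$-homomorphism* is a $*$-homomorphism between algebras containing $A$ that is the identity on $A$. An $A$-bimodular $*$-homomorphism on $CD$ extends to an $A$-homomorphism on $Z(\rho,D)$.

Using a Hamel basis, we represent each $A$-homomorphism into a sequence algebra by a pointwise bounded sequence of $*$-preserving linear maps that fix $A$. Such a sequence is equicontinuous on every finite-dimensional subspace.

**Proposition 3.1.** *Let $D\subset(\mathcal S\otimes1)'\subset B(\mathcal F\otimes H)$ be a separable C\*-algebra containing $1\otimes\pi(A)$, and put $Z=Z(1\otimes\pi,D)$. There are an $A$-homomorphism $\Theta=(\Theta_i):Z\to A_\infty$, integers $m_i\to\infty$, and C\*-subalgebras $C_i\subset A$, each a quotient of the cone over a matrix algebra, such that:*

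*(a) $\operatorname{dist}(\Theta_i(z),C_i)\to0$ for all $z\in CD$;*

*(b) $\liminf_iN_{m_i}(\Theta_i(w))\ge\|\sum_jw_j(1)(s_j\otimes1)\|$ for all $r$ and all $w\in M_r(Z)^n$.*

*Proof.* **Step 1: lifting $D$.** Let $M_m$ act by left multiplication on $L^2(M_m,\operatorname{tr})\otimes H$, and let $\mathcal R_m\cong B(\mathbb C^m\otimes H)$ be its commutant. The map
$$p(s)\Omega\otimes\xi\mapsto(p(X^{(m)})\otimes\xi)_m$$
identifies $\mathcal F\otimes H$ with a subspace of the ultraproduct of these Hilbert spaces. On this subspace $(X_j^{(m)})_m$ acts as $s_j\otimes1$.

Let $E$ be the C\*-algebra of those $y\in\prod\mathcal R_m$ for which this subspace is reducing, and let $q:E\to(\mathcal S\otimes1)'$ be restriction. The range of $q$ contains $1\otimes B(H)$ and the right multiplications by the $s_j$. So it is weakly dense.

In fact $q$ is onto. Let $y\in(\mathcal S\otimes1)'$ be a self-adjoint contraction. Choose a dense sequence $(\zeta^p)$ in $\mathcal F\otimes H$, and fix representing sequences for all $\zeta^p$ and $y\zeta^p$. By Kaplansky's theorem there are self-adjoint contractions $y^i\in E$ such that
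$$U_i=\{m\ge i:\ \|y^i_m\zeta^p_m-(y\zeta^p)_m\|<1/i\text{ for }p\le i\}\in\omega.$$
Put $y_m=y^i_m$ for the largest $i$ with $m\in U_i$, and $y_m=0$ if there is none. Then $(y_m)$ belongs to $E$ and lifts $y$.

Choose a separable C\*-subalgebra $E_0\subset E$ that contains the sequences $(1\otimes\pi(a))_m$ and has $q(E_0)=D$. Put $J=E_0\cap\ker q$.

**Step 2: passing to compact operators.** There are $m_i\to\infty$ and positive contractions $h_i\in\mathcal K(\mathbb C^{m_i}\otimes H)\subset\mathcal R_{m_i}$ such that
$$\|[h_i,y_{m_i}]\|\to0\ \ (y\in E_0),\qquad\|h_iy_{m_i}\|\to0\ \ (y\in J),\qquad\|h_i\zeta^p_{m_i}-\zeta^p_{m_i}\|\to0.\tag{3}$$
We may also require that, for all $r$, all $y\in M_r(E_0)^n$ and all columns $\zeta$ with entries among the $\zeta^p$,
$$\|\zeta_{m_i}\|\to\|\zeta\|,\qquad\Big\|\sum_jX_j^{(m_i)}(y_j)_{m_i}\zeta_{m_i}\Big\|\to\Big\|\sum_j(s_j\otimes1)q(y_j)\zeta\Big\|.\tag{4}$$

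By separability, it suffices to meet finitely many of these conditions within a given tolerance. First take $e$ far out in an approximate unit of $J$ that is quasicentral for $E_0$. Along $\omega$, we have $\|e_m\zeta^p_m\|\to0$ and the limits in (4) hold. Choose a large $m$ accordingly. Then take $k$ far out in a quasicentral approximate unit of the compact operators in $\mathcal R_m$, and put $h=k(1-e_m)k$.

The kernel of $\pi$ is prime. Since $A$ is separable, it is the kernel of an irreducible representation $\pi_1$ on a separable space $H_1$. Neither $\pi(A)$ nor $\pi_1(A)$ contains a nonzero compact operator, since otherwise $\pi$ would be of type I. By Voiculescu's theorem we can identify each $\mathcal R_{m_i}$ with $B(H_1)$ in such a way that $\|1\otimes\pi(a)-\pi_1(a)\|\to0$ for all $a\in A$. Write $\mathcal K=\mathcal K(H_1)$ and $Z_1=Z(\pi_1,\mathcal K)$.

In $C([0,1],B(H_1))_\infty$, let $\hat h$ be the class of the functions $u\mapsto uh_i$. For $y\in E_0$, let $\hat y$ be the class of the constant functions $y_{m_i}$. By (3), the formula $f\otimes y\mapsto\hat yf(\hat h)$ defines a $*$-homomorphism $\Gamma=(\Gamma_i)$ on $C([0,1],E_0)$. It kills $CJ$ and maps $CE_0$ into $(C\mathcal K)_\infty$. Since $CD=CE_0/CJ$, we get an $A$-homomorphism
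$$\Lambda=(\Lambda_i):Z\to(Z_1)_\infty,\qquad\Lambda_i(CD)\subset C\mathcal K.$$

For $g\in C([0,1],M_r(E_0))$, the last condition in (3) gives
$$\|\Gamma_i(g)(1)\zeta_{m_i}-g(1)_{m_i}\zeta_{m_i}\|\to0,$$
as one checks on elementary tensors. Apply this to lifts of the $w_j$, and use (4). The commuting algebras $\mathcal R_m$ and $M_m$ generate a copy of $\mathcal R_m\otimes M_m$, so
$$\liminf_iN_{m_i}(\Lambda_i(w)(1))\ge\Big\|\sum_jw_j(1)(s_j\otimes1)\Big\|.\tag{5}$$

**Step 3: excision.** Fix a unit vector $\xi\in H_1$, let $\varphi$ be its pure state, and take $e\in A_\omega$ as in (F5). Then $f(e)ag(e)=\varphi(a)(fg)(e)$ for $f,g\in C_0(0,1]$. In particular, $af(e)$ depends only on $f$ and $\pi_1(a)\xi$. By Kadison transitivity, $\pi_1(A)\xi=H_1$. Therefore
$$f\otimes|\pi_1(a)\xi\rangle\langle\pi_1(b)\xi|\ \longmapsto\ af(e)b^*$$
defines an $A$-bimodular $*$-homomorphism $C\mathcal K\to A_\omega$. Extend it to an $A$-homomorphism $\theta=(\theta_\nu):Z_1\to A_\omega$.

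Suppose $\theta(w)=0$. Multiplying $w$ on both sides by rank-one functions shows that $f(e)=0$ for every function $f(u)=u^2\langle w(u)\xi',\xi''\rangle$. Since $1$ lies in the spectrum of $e$, we get $w(1)=0$. Thus evaluation at $1$ factors through $\theta$, and
$$N_m(\theta(w))\ge N_m(w(1))\qquad(w\in M_r(Z_1)^n).\tag{6}$$

**Step 4: diagonalizing.** Choose a countable dense $\mathbb Q[i]$-$*$-subalgebra of $Z$ that meets both $A$ and $CD$ densely. Exhaust it by finite sets $G_i$. For each $i$, choose a finite-rank projection $p_i$ such that $\Lambda_i(G_i\cap CD)$ lies within $1/i$ of the cone $C(p_i\mathcal Kp_i)$. This cone is projective [Lo], so the restriction of $\theta$ to it lifts to $*$-homomorphisms $\theta_{i,\nu}$ into $A$.

For $\omega$-most $\nu$, the following hold with error at most $2/i$:

- $\theta_\nu$ is multiplicative on $\Lambda_i(G_i)$;
- $\theta_\nu$ does not increase the norms of $\Lambda_i(w)$ and $\Lambda_i(ww')-\Lambda_i(w)\Lambda_i(w')$, for $w,w'\in G_i$;
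- $\theta_\nu\Lambda_i(G_i\cap CD)$ lies in the range of $\theta_{i,\nu}$;
- (6) holds for $\theta_\nu$, with $m=m_i$ and $r\le i$, on tuples with entries in $\Lambda_i(G_i)$.

Choose such a $\nu(i)$, and let $C_i$ be the range of $\theta_{i,\nu(i)}$. The maps $\theta_{\nu(i)}\Lambda_i$ induce a contractive $*$-homomorphism from the countable subalgebra to $A_\infty$. Its continuous extension $\Theta$ satisfies (a), and satisfies (b) by (5). ∎

## 4. One perturbation

In §4 and §5, until the last step of the proof of Theorem A, the algebra $A$ is separable, unital, exact and non-nuclear. It has a non-injective factor representation $\pi_0$ on a separable Hilbert space [CE].

Fix $0<\eta\le1/40$, and choose $t$ so small that $\lambda e^\lambda\le\eta$. Take $\pi$, $x_j$ and $K$ from Lemma 2.2, and $\sigma_u$ from Lemma 2.1. Let $A$ act on $\mathcal F\otimes H$ by $1\otimes\pi$. This action commutes with every $\sigma_u(\mathcal S)$.

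Let $\mathcal T$ be the set of $\eta$-Lipschitz paths $T:[0,1]\to B(\mathcal F\otimes H)$ with $T_0=1$ and $T_u\sigma_0(\cdot)=\sigma_u(\cdot)T_u$. It is nonempty by Lemma 2.1. For $T\in\mathcal T$ and $a\in M_r(A)$, define the seminorm
$$|a|_T=\sup_u\max\big(\|[T_u,a]\|,\|[T_u,a^*]\|\big)\le2\eta\|a\|.$$

In the next proposition, (ii) says that this seminorm controls how far an element moves. Condition (iv) says that the movement itself is negligible for the next seminorm.

**Proposition 4.1.** *Let $T\in\mathcal T$, let $Y\subset A$ be a finite-dimensional subspace, and let $r,m_0\in\mathbb N$ and $\epsilon>0$. There are a unital $*$-preserving linear map $\psi:A\to A$, a path $T'\in\mathcal T$ and $m\ge m_0$ with the following properties. For all contractions $a,b\in M_r(Y)$, with $z=\psi(a)-a$:*

*(i) $\|\psi(a)\|\le1+\epsilon$ and $\|\psi(ab)-\psi(a)\psi(b)\|\le\epsilon$;*

*(ii) $\|z\|\le3|a|_T+\epsilon$;*

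*(iii) $|a|_{T'}\le|a|_T+\epsilon$;*

*(iv) $|z|_{T'},\ |a^*z|_{T'},\ |za^*|_{T'}\le\epsilon$.*

*Moreover, for all $y\in M_r(Y)^n$:*

*(v) $N_m(\psi(y))\ge\|\sum\pi(y_j)x_j\|-\epsilon\|y\|_{rc}$.*

The map $\psi$ need not be bounded on all of $A$.

*Proof.* The unitaries $V_u=T_u(T_u^*T_u)^{-1/2}$ form a norm-continuous path starting at $1$, and $V_u$ intertwines $\sigma_0$ with $\sigma_u$. We have $\|T_u\|\le1.1$, $\|1-T_u^*T_u\|\le0.21$ and $\|[T_u^*T_u,a]\|\le2.2|a|_T$. The binomial series for the inverse square root gives
$$\|[V_u,a]\|\le\big(0.79^{-1/2}+1.21\cdot0.79^{-3/2}\big)|a|_T\le3|a|_T.$$

The representations $\rho_u(a)=V_u^*(1\otimes\pi(a))V_u$ commute with $\mathcal S\otimes1$. Their ranges generate a separable C\*-algebra $D$, to which we apply Proposition 3.1. Define a unital $*$-homomorphism $\phi:A\to Z$ by $\phi(a)=(a,(\rho_u(a))_u)$. Then $\phi(a)-a\in M_r(CD)$ and $\|\phi(a)-a\|\le3|a|_T$ for $a\in M_r(A)$. Also
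$$\sum_j\rho_1(y_j)(s_j\otimes1)=V_1^*\Big(\sum_j(1\otimes\pi(y_j))\sigma_1(s_j)\Big)V_1,$$
and the operator in parentheses compresses to $\sum\pi(y_j)x_j$ on $\Omega\otimes H$. By compactness, $\psi=\Theta_i\phi$ satisfies (i), (ii) and (v), with $m=m_i$, for all large $i$.

It remains to find $T'$. The von Neumann algebra generated by $1$ and $C_i$ on $\mathcal F\otimes H$ is a direct sum of at most two matrix algebras over abelian algebras. So it is generated by an amenable group of unitaries. Averaging $T$ over this group with an invariant mean gives a path $T^{\flat,i}\in\mathcal T$ that commutes with $C_i$.

Work in $C([0,1],B(\mathcal F\otimes H))_\infty$, where $Z$ acts through $\Theta$. By Proposition 3.1(a), the class $T^\flat$ of $(T^{\flat,i})$ commutes with $CD$. For a positive contraction $c\in CD$, put
$$T^c=cT^\flat+(1-c)^{1/2}T(1-c)^{1/2}.$$
Lift $\Theta(c)$ to positive contractions $c_i\in A$. Then $T^c$ is represented by the paths
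$$T^{c,i}=c_i^{1/2}T^{\flat,i}c_i^{1/2}+(1-c_i)^{1/2}T(1-c_i)^{1/2}.$$
These lie in $\mathcal T$, because the $c_i$ commute with every $\sigma_u(\mathcal S)$.

For $w\in M_r(Z)$, both $cw$ and $wc$ lie in $M_r(CD)$. Hence $[cT^\flat,w]=T^\flat[c,w]$. As $c$ runs through an approximate unit of $CD$ that is quasicentral for $Z$, it follows that
$$\big\|[T^c,w]-(1-c)^{1/2}[T,w](1-c)^{1/2}\big\|\to0.$$
In particular, $\limsup_c\|[T^c,w]\|\le\|[T,w]\|$. If $w\in M_r(CD)$, then $(1-c)^{1/2}w$ and $w(1-c)^{1/2}$ tend to zero, and the definition of $T^c$ gives $\|[T^c,w]\|\to0$.

Both conclusions are uniform on compact sets. Apply the first to $a$ and $a^*$. Apply the second to $\phi(a)-a$, $a^*(\phi(a)-a)$, $(\phi(a)-a)a^*$ and their adjoints. Fix $c$ so that all errors are below $\epsilon/2$. Then $T'=T^{c,i}$ satisfies (iii) and (iv) for all large $i$. ∎

## 5. Proof of Theorem A

### The recursion

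Put $\delta_1=\eta$ and $\epsilon_k=\delta_{k+1}=(\delta_k/16)^2$. Choose $r_0$ and $d\in M_{r_0}(A)^n$ with
$$\|d\|_{rc}\le1,\qquad\Big\|\sum\pi(d_j)x_j\Big\|\ge\tfrac34K.$$
Let $Y_1\subset A$ be a finite-dimensional operator system containing the entries of $d$. Put $r_1=nr_0$ and choose $T^1\in\mathcal T$.

Given $Y_k$, $r_k$ and $T^k$, apply Proposition 4.1 with tolerance $\epsilon_k$ to obtain $\psi_k$, $T^{k+1}$ and $m_k$. Since $A$ is exact, (2) and compactness allow us to take $m_k>k$ so large that
$$N_{m_k}(a)\le3\|a\|_{rc}\qquad(a\in M_{r_k}(Y_k)^n).\tag{7}$$
Put $r_{k+1}=m_kr_k$. Choose a finite-dimensional operator system $Y_{k+1}$ containing:

- all products of two elements of $Y_k+\psi_k(Y_k)$;
- the set $\psi_k(Y_kY_k)$;
- the $k$th term of a fixed dense sequence in $A$.

Write $\mathbf Y_k=M_{r_k}(Y_k)$, regarded as lying in the upper left corner of $\mathbf Y_{k+1}$. Write $|\cdot|_k$ for $|\cdot|_{T^k}$.

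Now fix $S\subset\mathbb N$. Let $\psi_k^S=\psi_k$ for $k\in S$, and $\psi_k^S=\mathrm{id}$ otherwise. In both cases (i)–(iv) hold. Put
$$\Psi_k^l=\psi^S_{l-1}\circ\dots\circ\psi_k^S,\qquad\Psi_k^k=\mathrm{id}.$$
For contractions $a,b\in\mathbf Y_k$, condition (i) gives
$$\|\Psi_k^l(a)\|\le2,\qquad\|\Psi_k^l(ab)-\Psi_k^l(a)\Psi_k^l(b)\|\le16\epsilon_k.\tag{8}$$
For the second bound, note that the defect created at stage $j$ lies in $\mathbf Y_{j+1}$ and has norm at most $4\epsilon_j$. The later maps at most double its norm.

### The errors do not accumulate

We need an elementary estimate:
$$\|z^*w\|,\ \|zw^*\|\le\gamma\quad\Longrightarrow\quad\|z+w\|\le\max(\|z\|,\|w\|)+3\sqrt\gamma.\tag{9}$$
Passing to off-diagonal $2\times2$ matrices, we may assume that $z$ and $w$ are self-adjoint. Let $p$ be the spectral projection of $|z|$ for $(\sqrt\gamma,\infty)$. Then $\|z-pz\|\le\sqrt\gamma$ and $\|pw\|\le\sqrt\gamma$. So $z+w$ is within $3\sqrt\gamma$ of $pz+(1-p)w(1-p)$, which proves (9).

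**Lemma 5.1.** *For $l\ge k$ and $a\in\mathbf Y_k$,*
$$\|\Psi_k^l(a)-a\|\le3|a|_k+\delta_k\|a\|\le7\eta\|a\|.$$

*Proof.* Fix $l$ and use downward induction on $k$. The case $k=l$ is trivial. Let $k<l$ and $\|a\|\le1$, and put
$$\Psi=\Psi_{k+1}^l,\qquad z=\psi_k^S(a)-a,\qquad w=\Psi(a)-a,\qquad\beta=3\epsilon_k+\delta_{k+1}=4\epsilon_k.$$
Then
$$\Psi_k^l(a)-a=z+w+(\Psi(z)-z).\tag{10}$$
By (ii), (iii) and the induction hypothesis, $\|z\|$ and $\|w\|$ are at most $3|a|_k+\beta\le1$.

The elements $z$, $a^*z$ and $za^*$ are contractions in $\mathbf Y_{k+1}$. By (iv) and the induction hypothesis, $\Psi$ moves each of them by at most $\beta$. Now
$$w^*z=\Psi(a^*)\big(z-\Psi(z)\big)+\big(\Psi(a^*)\Psi(z)-\Psi(a^*z)\big)+\big(\Psi(a^*z)-a^*z\big).$$
There is a similar identity for $zw^*$. By (8),
$$\|w^*z\|,\ \|zw^*\|\le2\beta+16\epsilon_{k+1}+\beta\le4\beta.\tag{11}$$
Combining (9), (10) and (11) gives
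$$\|\Psi_k^l(a)-a\|\le3|a|_k+2\beta+6\sqrt\beta\le3|a|_k+8\sqrt\beta=3|a|_k+\delta_k.$$
The general case follows by homogeneity. ∎

### The algebras $B_S$

Let $a\in Y_k$ with $\|a\|\le1/2$. Put $a_j=\Psi_k^j(a)$ and $z_j=a_{j+1}-a_j$. Equations (10) and (11), applied to the contraction $a_j$, give $\|z_j^*(a_l-a_{j+1})\|\le20\epsilon_j$ for $l>j$. Hence
$$\Big\|(a_l-a_i)^*(a_l-a_i)-\sum_{j=i}^{l-1}z_j^*z_j\Big\|\le40\sum_{j\ge i}\epsilon_j.$$
So the partial sums of $\sum z_j^*z_j$ are bounded, and the series converges strongly in the universal representation of $A$. The same estimate then shows that $(a_l)$ is strongly Cauchy.

We may therefore define $*$-preserving linear maps $\Psi_k:Y_k\to A^{**}$ by the strong limits $\Psi_k(a)=\lim_l\Psi_k^l(a)$. They satisfy $\Psi_k=\Psi_l\Psi_k^l$, so their ranges increase. Let $B_S$ be the norm closure of the union of these ranges.

For contractions $a,b\in Y_k$ and $l>k$, we have $a_lb_l\in Y_l$. By (8), the product $\Psi_k(a)\Psi_k(b)$ is within $64\epsilon_l$ of $\Psi_l(a_lb_l)$. Thus $B_S$ is a separable unital C\*-subalgebra of $A^{**}$.

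Lemma 5.1 gives
$$\|\Psi_k(a)-a\|\le7\eta\|a\|\le\tfrac14\|a\|\qquad(a\in\mathbf Y_k).\tag{12}$$
In particular, $\frac34\|a\|\le\|\Psi_k(a)\|\le\frac54\|a\|$. Since $r_k\to\infty$, every contraction in either of $M_r(A)$ and $M_r(B_S)$ is within $28\eta/3$ of the other algebra.

### Distinguishing the algebras

Let $b=\Psi_1(d)\in M_{r_0}(B_S)^n$. Applying (12) to the row and the column formed by $d$ gives $\|b\|_{rc}\le5/4$.

Let $k\in S$ and $y=\Psi_1^k(d)$. By Lemma 5.1, $\|y-d\|_{rc}\le1/4$. The definition of $K$ then gives $\|\sum\pi(y_j)x_j\|\ge K/2\ge10$. By (v), $N_{m_k}(\psi_k(y))\ge9$. The matrix $\sum\psi_k(y_j)\otimes X_j^{(m_k)}$ lies in $\mathbf Y_{k+1}$, and $\Psi_{k+1}$ maps it to $\sum b_j\otimes X_j^{(m_k)}$. Therefore
$$N_{m_k}(b)\ge\tfrac{27}4>\tfrac{25}4\ge5\|b\|_{rc}\qquad(k\in S).\tag{13}$$
By (2), $B_S$ is not exact when $S$ is infinite.

If $k\notin S$, then $\Psi_k=\Psi_{k+1}$ on $Y_k$. Let $c=\Psi_k(a)$, where $a\in M_r(Y_k)^n$ and $nr\le r_k$. By (7) and (12),
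$$N_{m_k}(c)\le\tfrac54\cdot3\|a\|_{rc}\le5\|c\|_{rc}.$$
If $\mathbb N\setminus S$ is infinite, density gives
$$\limsup_{k\notin S}N_{m_k}(c)\le5\|c\|_{rc}\qquad(r\ge1,\ c\in M_r(B_S)^n).\tag{14}$$

Injective $*$-homomorphisms preserve $N_m$ and $\|\cdot\|_{rc}$. By (13) and (14), $B_S$ does not embed in $B_{S'}$ when $S\setminus S'$ is infinite. Let $S$ range over an almost disjoint family of $2^{\aleph_0}$ infinite subsets of $\mathbb N$.

### Returning to the given representation

Let $A_0\subset B(\mathcal H)$ be the possibly non-unital algebra in Theorem A. Apply the construction to the algebra $A$ obtained by adjoining a new unit, with $\eta=\min(1,\varepsilon)/40$.

Write $A^{**}=A_0^{**}\oplus\mathbb C$, and let $\chi$ be the character given by the second summand. Put $B_S^0=B_S\cap\ker\chi$. Then $B_S$ is the unitization of $B_S^0$, so the $B_S^0$ are non-exact and do not embed in one another. The map $y\mapsto y-\chi(y)1$ has cb norm at most $2$. So every contraction in either of $M_r(A_0)$ and $M_r(B_S^0)$ is within $19\eta$ of the other algebra.

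Let $\iota:A_0^{**}\to B(\mathcal H)$ be the normal extension of the inclusion. It is isometric on $A_0$, so $\|\iota(b)\|\ge(1-38\eta)\|b\|$ for $b\in B_S^0$. Hence it is injective on $B_S^0$. Rescaling approximants into the unit ball gives
$$d_{cb}(A_0,\iota(B_S^0))\le38\eta<\varepsilon.$$

Finally, the weak closure of $\iota(B_S^0)$ is contained in that of $A_0$. By Kaplansky's theorem their distance is less than $1$, so they are equal. This proves Theorem A. ∎

## 6. Proofs of Theorems B, C and D

**Proof of Theorem B.** Fix a small $t>0$, and choose $n\ge2$ with $t^2\sqrt n>16$. Take $H=\mathcal F$ and $x_j=\frac12tn^{-1/4}s_j$. By (1), $\|\sum x_j\otimes\bar x_j\|\le t^2$, while $\sum\tau(x_j^2)>4$.

Let $\mathcal E=C^*(\ell_1,\dots,\ell_n)$ be the Cuntz–Toeplitz algebra. It is nuclear and contains $\mathcal S$ and $\mathcal K(\mathcal F)$. Lemma 2.1 gives $\sigma_u:\mathcal S\to\mathcal E\otimes\mathcal S$, and these maps are injective because $\mathcal S$ is simple. On $\ell^2\otimes\mathcal F\otimes\mathcal F$, put
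$$J=\mathcal K(\ell^2\otimes\mathcal F)\otimes\mathcal S,\qquad A_u=1\otimes\sigma_u(\mathcal S)+J\quad(u=0,1).$$
Both algebras lie in $(\mathcal K(\ell^2)+\mathbb C1)\otimes\mathcal E\otimes\mathcal E$, so they are exact. For matrices $y$ over $\mathcal S$ and $k$ over $J$, we have $\|y\|\le\|1\otimes\sigma_u(y)+k\|$. Hence $d_{cb}(A_0,A_1)\le4\lambda$, which tends to $0$ with $t$.

The ideal $J$ is simple and essential, so it is the smallest nonzero ideal of $A_u$. Nuclearity of the Busby map $A_u/J\to M(J)/J$ is therefore an isomorphism invariant. For $u=0$ this map factors through $\mathcal E$, so it is nuclear.

Suppose it is nuclear for $u=1$. Slice by the vector states of $e_i\otimes\Omega$, where $(e_i)$ is the basis of $\ell^2$, and take a weak\* limit along $\omega$. This gives a unital completely positive map $M(J)/J\to\mathcal S''$. Composing with the Busby map gives a nuclear map $\mathcal S\to\mathcal S''$ with $s_j\mapsto x_j$.

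By Arveson's extension theorem and weak\* compactness, this map extends to a completely positive contraction $\mu:B(\mathcal F)\to\mathcal S''$. Put $\alpha_j=\mu(\ell_j)$. Then $x_j=\alpha_j+\alpha_j^*$ and $\sum\alpha_j\alpha_j^*\le1$. So $\sum\tau(x_j^2)\le4$, a contradiction. ∎

**Proof of Theorem C.** We may assume that $A$ is unital. The algebra $\mathcal S$ is the reduced free product of $n$ copies of $C[-2,2]$ with the semicircle law. Each copy is isomorphic, preserving the state, to the even functions in $C(\mathbb T)$. Taking the free product of conditional expectations [BO, §4.8] shows that $\mathcal S$ embeds with expectation in $C_r^*(\mathbb F_n)$, and hence in $C_r^*(\mathbb F_2)$. The hypothesis therefore gives $A\otimes_{\max}\mathcal S=A\otimes\mathcal S$ for every $n$.

If $A$ is not nuclear, then $A^{**}$ is not injective. Apply Lemmas 2.2 and 2.1 to the universal representation, with $t=1/2$. The representations $1\otimes\pi$ and $\sigma_1$ commute. So, for $d\in M_r(A)^n$,
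$$\Big\|\sum\pi(d_j)x_j\Big\|\le\Big\|\sum(1\otimes\pi(d_j))\sigma_1(s_j)\Big\|\le\Big\|\sum d_j\otimes s_j\Big\|\le2\|d\|_{rc}.$$
This contradicts $K\ge20$.

Now let $A$ be exact with the local lifting property. The algebra $C_r^*(\mathbb F_2)$ is a quotient $W/I$ of a C\*-algebra with the weak expectation property, and $A\otimes_{\max}W=A\otimes W$ by Kirchberg's theorem; see [Ki] or [BO, Chapter 13]. By exactness,
$$A\otimes_{\max}(W/I)=(A\otimes W)/(A\otimes I)=A\otimes(W/I).$$
The first assertion now applies. ∎

**Proof of Theorem D.** Choose $\gamma$ with $d(A,B)<\gamma<1/3$. Let $c\in B$ be strictly positive, let $\epsilon>0$, and put $b=(c-\epsilon)_+$. By the Hjelmborg–Rørdam criterion [HR], in the form stated in [PTWW, §4], it suffices to find $b'\in B_+$ with $bb'=0$ and $b\precsim b'$.

Choose a positive contraction $e\in B$ with $eb=b$, and a contraction $a\in A$ with $\|a-e\|<\gamma$. Since $A$ is stable, there are isometries $S_i\in M(A)$ with $\|aS_i\|\to0$. For large $i$, the contraction $v=S_ia\in A$ satisfies $v^*v=a^*a$ and $\|ev\|<\gamma$. Choose $w\in B$ with $\|w-v\|<\gamma$. Then $\|(1-e)w-v\|<2\gamma$.

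If $\xi$ is in the range of $b^{1/2}$, then $e\xi=\xi$, and so
$$\|(1-e)w\xi\|\ge\|a\xi\|-2\gamma\|\xi\|\ge(1-3\gamma)\|\xi\|.$$
Thus $x=(1-e)wb^{1/2}\in B$ satisfies $bx=0$ and $x^*x\ge(1-3\gamma)^2b$. Take $b'=xx^*$. ∎
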